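\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\ac}{{\mathcal A}}
\newcommand{\ec}{{\mathcal E}}
\newcommand{\pc}{{\mathcal P}}
\newcommand{\wc}{{\mathcal W}}
\newcommand{\yc}{{\mathcal Y}}
\newcommand{\Rk}{{\mathcal R}_\kappa}
\newcommand{\Kk}{{\mathcal K}_\kappa}
\newcommand{\Ok}{{\mathcal O}_\kappa}
\newcommand{\Vk}{{\mathcal V}_\kappa}
\newcommand{\Ck}{{\mathcal C}_\kappa}
\newcommand{\Tk}{\overline{\mathcal T}_\kappa}
\newcommand{\ot}{\otimes}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
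\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\def\pf{\begin{proof}}
\def\epf{\end{proof}}

\begin{document}

\title[The Kazhdan--Lusztig correspondence]{The Kazhdan--Lusztig correspondence\\ at negative and admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kazhdan--Lusztig correspondence between affine Lie algebras and quantum groups at roots of 1 in every Lie type, at all negative rational shifted levels and at all admissible levels.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra, $k$ a level and $\kappa=k+h^\vee$. For negative rational $\kappa$, Kazhdan and Lusztig \cite{KL, L2} identified a braided category of $\widehat\g$-modules with the category of representations of a quantum group at a root of 1. Their proof depends on rigidity, which they obtained under a lower bound, depending on the type, for the numerator of $\kappa$; see also \cite{CF}. Finkelberg \cite{F} deduced, with a few exceptions, an equivalence of fusion categories at positive integer levels. The search for a direct proof of his result is surveyed in \cite{P}.

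At an admissible level, the ordinary modules over the simple affine vertex algebra $L_k(\g)$ form a semisimple braided category \cite{Ar, CHY}; see \cite{C, EP} for its rigidity. It is expected to be the fusion category of a quantum group. This was proved for $\mathfrak{sl}_2$ by McRae and Yang \cite{MY}, and very recently in type $A$ by Creutzig, Gannon and Yang \cite{CGY} and by Liu and Wang \cite{LW}. These proofs use reconstruction theorems specific to type $A$.

In Theorems \ref{negative} and \ref{admissible} we show, for every $\g$, that
\begin{itemize}
\item for every rational $\kappa<0$, the Kazhdan--Lusztig category is braided equivalent to the category of finite-dimensional representations of Lusztig's quantum group, and in particular is rigid;
\item for every admissible $k$, the category of ordinary $L_k(\g)$-modules is ribbon equivalent to the semisimplified category of quantum tilting modules.
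\end{itemize}
To our knowledge, the second statement was open for non-integer levels outside type $A$, and no published proof of the first covers all levels. For positive $\kappa$ we use Huang's theorem \cite{H2} on the existence of the braided structure, recalled in Theorem \ref{huang}.

\medbreak
Both results come from Theorem \ref{lifting}, which recognizes the quantum group from the multiplicities of standard objects in tensor products and from the braiding on highest weights. Neither semisimplicity nor rigidity is assumed there. The method is taken from the characterization of quantum groups by Andruskiewitsch and Schneider \cite[Section 5]{AS}. One reads the generators and their coproducts off a diagonal braiding. If a defining relation failed, the first such relation would be a new skew-primitive element, and its degree is not allowed. As in \cite{AS}, polynomial growth gets the argument started. Here it shows that a certain limit of multiplicity spaces is a fiber functor.

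This limit and its monoidal structure are variants of those in \cite[Part IV]{KL}, see also \cite{NT}; the growth argument takes the place of rigidity. The estimate behind it is the familiar amenability of the representation ring of $\g$, {\it cf.} \cite{B}. Assembling a group from its rank one pieces goes back to proofs of the isogeny theorem such as \cite{St}. The passage from Weyl modules to $L_k(\g)$-modules follows \cite{MY}.

\medbreak
Section 1 fixes notation and introduces categories of Weyl type. In Section 2 we check that affine Lie algebras provide such categories. The fiber functor is constructed in Section 3 and lifted to the quantum group in Section 4. The main Theorems are proved in Section 5.

\section{Preliminaries}

\subsection*{Notation}
The ground field is $\C$, and $0\in\N$. We write $P$, $P^+$, $Q^+$, $\alpha_i$, $\omega_i$, $\rho$, $\wc$ for the weight lattice of $\g$, the dominant weights, the $\N$-span of the simple roots, the simple roots, the fundamental weights, their sum, and the Weyl group. We put $\mu_i=\langle\mu,\alpha_i^\vee\rangle$, and $\mu\le\lambda$ if $\lambda-\mu\in Q^+$. The simple $\g$-module of highest weight $\lambda$ is $V(\lambda)$, and $V(\lambda^*)$ is its dual. A statement holds for $\lambda\gg0$ if it holds on some translate of $P^+$.

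Long roots have square length 2, and $r\in\{1,2,3\}$ is the lacing number. We fix $\kappa\in\Q^\times$ and set
$$\chi(\lambda,\mu)=e^{\pi\mathrm i(\lambda,\mu)/\kappa},\qquad q=e^{\pi\mathrm i/r\kappa},\qquad q_i=\chi(\alpha_i,\omega_i).$$
Associativity constraints are omitted from the notation.

By a \emph{highest weight category} we mean a $\C$-linear abelian category with objects of finite length and simple objects indexed by $P^+$, such that the Serre subcategory attached to any finite lower set of $(P^+,\le)$ is the module category of a quasi-hereditary algebra. We use the usual properties of standard, costandard and tilting objects \cite{R}.

\subsection*{Quantum groups at roots of 1}
Let $\Rk$ be the category of finite-dimensional unital modules over Lusztig's algebra $\dot U$ with divided powers, specialized at $v=q^{-1}$ \cite[Chapter 31]{L1}. An object is a $P$-graded space with graded actions of the algebras $U^+$ and $U^-$, generated by the $E_i^{(n)}$ and the $F_i^{(n)}$, such that on vectors of weight $\mu$
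\begin{align}
E_i^{(a)}F_j^{(b)}&=F_j^{(b)}E_i^{(a)},\qquad i\neq j,\label{mixed}\\
E_i^{(a)}F_i^{(b)}&=\sum_{t\ge0}\qbin{a-b+\mu_i}{t}_{q_i}F_i^{(b-t)}E_i^{(a-t)},\label{linking}
\end{align}
and \eqref{linking} also holds with $E$, $F$ exchanged and $\mu$ replaced by $-\mu$. Let $K_i$ act on weight $\mu$ by $\chi(\alpha_i,\mu)=q_i^{\mu_i}$. On a tensor product,
\begin{align}
F_i^{(n)}&=\sum_{a+b=n}q_i^{-ab}\,F_i^{(a)}\ot F_i^{(b)}K_i^a,\label{coF}\\
E_i^{(n)}&=\sum_{a+b=n}q_i^{-ab}\,E_i^{(a)}K_i^{-b}\ot E_i^{(b)}.\label{coE}
\end{align}
The category $\Rk$ is rigid and braided \cite[Chapter 32]{L1}. For $x$, $y$ of weights $\mu$, $\nu$,
\begin{equation}\label{Rmatrix}
c(x\ot y)=\chi(\mu,\nu)\Big(1+\sum_{\beta>0}\Theta_\beta\Big)(y\ot x),\qquad \Theta_\beta\in U^-_{-\beta}\ot U^+_\beta.
\end{equation}
The twist acts on the Weyl module $W(\lambda)$ by $\chi(\lambda,\lambda+2\rho)$.

For a fixed $i$, a \emph{$U_i$-module} is a finite-dimensional $P$-graded module over the rank one algebra generated by the $E_i^{(n)}$ and $F_i^{(n)}$. A \emph{$B_i$-module} is defined likewise using only the $F_i^{(n)}$, subject to
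\begin{equation}\label{divided}
F_i^{(a)}F_i^{(b)}=\qbin{a+b}{a}_{q_i}F_i^{(a+b)}.
\end{equation}

The following facts hold with no restriction on the order of $q$. Parts (a) and (c) are consequences of Kempf's vanishing theorem \cite{APW, RH}; for tensor products see \cite[27.3]{L1}. Part (b) is the theory of Steinberg modules \cite{A, AK, N}.

\begin{teo}\label{known}
(a). $\Rk$ is a highest weight category with standard objects $W(\lambda)$, and $\ch W(\lambda)=\ch V(\lambda)$. Projective modules and tensor products of Weyl modules have Weyl filtrations.

(b). If $N\ge1$ and $q^N=1$, then $W((N-1)\rho)$ is simple and projective.

(c). Restriction from $U_i$-modules to $B_i$-modules is fully faithful, and its image is closed under extensions. \qed
\end{teo}

\begin{lema}\label{rankone}
(a). Let $W\neq0$ be a $U_i$-module and $M$ a $B_i$-module. If $W\ot M$ extends to a $U_i$-module, then so does $M$.

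(b). Let $z$ be a linear endomorphism of degree $\gamma$ of a $U_i$-module $M$. Assume that $\gamma_i<0$ and $z$ commutes with all $E_i^{(n)}$, or that $\gamma_i>0$ and $z$ commutes with all $F_i^{(n)}$. Then $z=0$.
\end{lema}

\pf (a). Let $N_0$ be the kernel of the evaluation $N=W^*\ot W\to\C$. Then $M$ is the cokernel of a $B_i$-linear map $N_0\ot N\ot M\to N\ot M$. Both terms extend to $U_i$, and the map is $U_i$-linear by Theorem \ref{known} (c).

(b). In the first case $z:M\ot\C_\gamma\to M$ commutes with the $E_i^{(n)}$ by \eqref{coE}. By duality it is a vector of weight $\gamma$, killed by all $E_i^{(n)}$ with $n>0$, in a finite-dimensional $U_i$-module. Such a vector is zero since $\gamma_i<0$. The second case is symmetric. \epf

\subsection*{Categories of Weyl type}
Let $(\Delta_\lambda)_{\lambda\in P^+}$ be objects of a $\C$-linear abelian category such that
\begin{itemize}
\item[(W1)] $\End\Delta_\lambda=\C$; $\Hom(\Delta_\lambda,\Delta_\mu)=0$ unless $\lambda\le\mu$; $\Ext^1(\Delta_\lambda,\Delta_\mu)=0$ unless $\lambda<\mu$.
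\end{itemize}
Let $\ec$ be the exact category of objects having a finite filtration with factors $\Delta_\lambda$. We call the $\lambda$ which occur the \emph{constituents} of the object.

Let $\Lambda\subset P^+$ be a lower set. By (W1) the factors of a filtration can be reordered, so that every $Z\in\ec$ has a unique quotient $Z_\Lambda\in\ec$ with constituents in $\Lambda$ whose kernel lies in $\ec$ and has no constituent in $\Lambda$. The functor $Z\mapsto Z_\Lambda$ is exact. The kernel of $Z_{\le\nu}\to Z_{<\nu}$ is $M_\nu(Z)\ot\Delta_\nu$, where
$$M_\nu(Z)=\Hom(\Delta_\nu,Z_{\le\nu}).$$
Thus $M_\nu$ is an exact functor. If no constituent of $Z$ is $>\nu$, then $M_\nu(Z)=\Hom(\Delta_\nu,Z)$. We put $M_\nu=0$ for $\nu\notin P^+$.

\begin{defi}\label{weyltype}
We say that $\ec$ is \emph{of Weyl type} if, in addition,
\begin{itemize}
\item[(W2)] $\ec$ is braided monoidal with unit $\Delta_0$, and $\ot$ is bilinear and exact in each variable;
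\item[(W3)] $\dim M_\nu(\Delta_\lambda\ot\Delta_\mu)=[V(\lambda)\ot V(\mu):V(\nu)]$;
\item[(W4)] the braiding $c$ acts on the line $M_{2\lambda}(\Delta_\lambda\ot\Delta_\lambda)$ by $\chi(\lambda,\lambda)$.
\end{itemize}
We then write $\ch Z=\sum_\nu\dim M_\nu(Z)\ch V(\nu)$.
\end{defi}

\begin{lema}\label{iota}
If $\ec$ is of Weyl type, there are monomorphisms $\iota_{\lambda,\mu}:\Delta_{\lambda+\mu}\to\Delta_\lambda\ot\Delta_\mu$ with cokernel in $\ec$ such that $\iota_{0,\lambda}=\iota_{\lambda,0}=\id$,
$$(\iota_{\lambda,\mu}\ot1)\iota_{\lambda+\mu,\nu}=(1\ot\iota_{\mu,\nu})\iota_{\lambda,\mu+\nu},\qquad c\,\iota_{\lambda,\mu}=\chi(\lambda,\mu)\iota_{\mu,\lambda}.$$
\end{lema}

\pf Choose generators $\iota_{\lambda,\mu}$ of the lines $M_{\lambda+\mu}(\Delta_\lambda\ot\Delta_\mu)$. They are coassociative up to a normalized 3-cocycle on the free commutative monoid $P^+$. Antisymmetrization identifies $H^3(P^+,\C^\times)$ with $\Hom(\Lambda^3P,\C^\times)$. The braid equation on the line $M_{\lambda+\mu+\nu}(\Delta_\lambda\ot\Delta_\mu\ot\Delta_\nu)$ says that our cocycle has trivial antisymmetrization. So we may assume that $\iota$ is coassociative.

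By the hexagon axioms, $c\,\iota_{\lambda,\mu}=\chi'(\lambda,\mu)\iota_{\mu,\lambda}$ for a bicharacter $\chi'$. By (W4), $\chi/\chi'$ is alternating, hence of the form $b(\lambda,\mu)/b(\mu,\lambda)$ for a bicharacter $b$. Multiply $\iota$ by $b$. \epf

Let $M^*_\nu(Z)$ be the dual of $M_\nu(Z)$. We write $f\circ\phi$ for the pull-back of $f\in M_\nu^*(Z)$ along a morphism $\phi$, and $t_\nu\in M^*_\nu(\Delta_\nu)$ for the element dual to the identity. The map $b\ot b'\mapsto(b\ot b')\iota$ identifies $M_\nu(Z)\ot M_\eta(Z')$ with $M_{\nu+\eta}(Z_{\le\nu}\ot Z'_{\le\eta})$. Dualizing and pulling back to $Z\ot Z'$ gives a natural product
$$M^*_\nu(Z)\ot M^*_\eta(Z')\to M^*_{\nu+\eta}(Z\ot Z'),\qquad f\ot g\mapsto f\cdot g.$$
It is associative, and
\begin{equation}\label{commut}
(t_\nu\cdot t_\eta)\circ\iota_{\nu,\eta}=t_{\nu+\eta},\qquad (g\cdot f)\circ c_{Z,Z'}=\chi(\nu,\eta)\,f\cdot g.
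\end{equation}
Indeed, naturality reduces these assertions to standard objects, where they are Lemma \ref{iota}.

\section{Affine modules with a Weyl filtration}

Let $\Ok$ be the category of smooth $\widehat\g$-modules of level $k=\kappa-h^\vee$ which are direct sums of finite-dimensional generalized eigenspaces of the Sugawara operator $L_0$, with eigenvalues in a finite union of sets $a+\N$. We denote by $M'$ the contragredient of $M$. The Weyl module $\V_\lambda$ is induced from the $\g[t]$-module $V(\lambda)$. Its lowest $L_0$-eigenvalue is $h_\lambda=(\lambda,\lambda+2\rho)/2\kappa$, and its simple quotient is $\LL_\lambda$. Let
$$\Vk\subset\Kk\subset\Ok$$
be the full subcategories of modules with a finite Weyl filtration and of finitely generated modules. The objects of $\Kk$ are the $C_1$-cofinite modules over the vertex algebra $\V_0$. Put $\n=t^{-1}\g[t^{-1}]$.

Write $\mu\preceq\lambda$ for $\mu\le\lambda$ if $\kappa<0$, and for $\mu\ge\lambda$ if $\kappa>0$. Let $\wc_\kappa$ be the group generated by the reflections in the hyperplanes $\langle\xi,\alpha^\vee\rangle=m$, where $\alpha$ is a root and $m\in\Z\cap\frac{2\kappa}{(\alpha,\alpha)}\Z$.

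\begin{lema}\label{linkage}
(a). If $\LL_\mu$ is a subquotient of $\V_\lambda$, then $\mu\preceq\lambda$ and $\mu+\rho\in\wc_\kappa(\lambda+\rho)$.

(b). If $\Ext^1(\V_\mu,\V_\lambda)\ne0$, the same conclusions hold, and $\mu\neq\lambda$.
\end{lema}

\pf (a). By \cite{KK}, one passes from $\lambda+\rho$ to $\mu+\rho$ by steps $\xi\mapsto\xi'=\xi-m\alpha$, where $\alpha$ is a root, $n\in\N$ and $m=\langle\xi,\alpha^\vee\rangle+2n\kappa/(\alpha,\alpha)$ is a positive integer. Each step is a reflection in $\wc_\kappa$. If $\kappa<0$, then $\xi'$ lies on the segment $[\xi,s_\alpha\xi]$. Hence $\mu+\rho$ is in the convex hull of $\wc(\lambda+\rho)$, and $\mu\le\lambda$. If $\kappa>0$, then $\xi\in[\xi',s_\alpha\xi']$, and we get $\lambda\le\mu$.

(b). If all eigenvalues of $L_0$ on $M$ are $\ge h_\mu$, then $\Ext^1(\V_\mu,M)=0$, as one sees by lifting $V(\mu)$. This and duality give $\Ext^1(\V_\mu,\V_\nu')=0$ for all $\mu,\nu$. Now $\V_\lambda$ has a finite filtration whose factors are simple or have all their eigenvalues $\ge h_\mu$. So $\Ext^1(\V_\mu,\LL_\nu)\neq0$ for a subquotient $\LL_\nu$ of $\V_\lambda$. Therefore $\Hom(\V_\mu,\V'_{\nu^*}/\LL_\nu)\ne0$. As $\V'_{\nu^*}$ and $\V_\nu$ have the same character, $\LL_\mu$ is a subquotient of $\V_\nu$ and $\mu\neq\nu$. Apply (a) twice. \epf

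We quote the existence of the tensor structure from \cite{H2}. For $\kappa<0$ it is in \cite[Parts I, II]{KL} and \cite{Z, H1}.

\begin{teo}\label{huang}
$\Kk$ is a braided monoidal category with unit $\V_0$. The product $X\boxtimes Y$ represents the logarithmic intertwining operators $\yc$ on $X\ot Y$, and the braiding is given by the skew-symmetry $\yc(a,x)b\mapsto e^{xL_{-1}}\yc(b,e^{\pi\mathrm i}x)a$. \qed
\end{teo}

The image of an intertwining operator on $C_1$-cofinite modules is $C_1$-cofinite \cite{Mi}, so the universal property holds for all targets in $\Ok$. Let $\Gamma=\g\ot\C[z^{\pm1},(z-1)^{-1}]$ act on $X\ot Y\ot M$ through the expansions at $1$, $0$, $\infty$. The description of intertwining operators by coinvariants, see \cite{Z} and \cite[Chapter 9]{FB}, reads
\begin{equation}\label{blocks}
\Hom(X\boxtimes Y,M')\simeq H_0(\Gamma,X\ot Y\ot M)^*,\qquad X,Y\in\Kk,\quad M\in\Ok.
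\end{equation}
In particular $\boxtimes$ is right exact.

For negative $\kappa$, the stability of $\Vk$ under $\boxtimes$ is due to Kazhdan and Lusztig \cite[Part IV]{KL}. We give an argument which covers both signs.

\begin{prop}\label{affine}
(a). If $\kappa<0$, then $\Vk$ is of Weyl type, with $\Delta_\lambda=\V_\lambda$.

(b). If $\kappa>0$, then the category obtained from $\Vk$ by reversing the arrows and the order of the tensor factors is of Weyl type, with $\Delta_\lambda=\V_{\lambda^*}$.
\end{prop}

\pf (W1) follows from Lemma \ref{linkage}.

By partial fractions and the PBW theorem, $\V_\lambda\ot\V_\mu\ot\V_\nu$ is the $\Gamma$-module induced from the $\g$-module $V(\lambda)\ot V(\mu)\ot V(\nu)$. By the lemmas of Shapiro and Whitehead, its $H_0$ is the space of $\g$-coinvariants of this triple product, and its $H_1$ is zero. Hence $H_1(\Gamma,X\ot Y\ot M)=0$ for $X,Y,M\in\Vk$, and \eqref{blocks} is exact in each variable on $\Vk$.

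Let $X,Y\in\Vk$ and $Z=X\boxtimes Y$. We claim that any extension $0\to Z'\to E\to\V_\nu\to0$ splits. Let $N\subset E$ be the finite-dimensional $\g[t]$-module generated by a lift of $V(\nu)$, and let $N_0=N\cap Z'$. Then $0\to\Ind N_0\to\Ind N\to\V_\nu\to0$ is exact in $\Vk$. The functor $M\mapsto\Hom(M,Z')=\Hom(Z,M')$ is exact on $\Vk$, so the map $\Ind N_0\to Z'$ extends to $\Ind N$. Subtracting this extension from the natural map $\Ind N\to E$ gives a splitting. Thus $\Ext^1(Z,\V'_\nu)=0$ for all $\nu$.

Write $Z=T/S$, where $T\in\Vk$ is induced from a finite-dimensional $\g[t]$-submodule generating $Z$. For any $M\in\Ok$,
\begin{equation}\label{ncoinv}
\Hom(M,\V_\nu')=\Hom_\g(M/\n M,V(\nu)^*).
\end{equation}
The vanishing of $\Ext^1$ thus shows that $S/\n S\to T/\n T$ is injective. Since $T$ is free over $U(\n)$, we get $H_1(\n,Z)=0$. Hence the graded $U(\n)$-module $Z$ is free, of finite rank. A simple $\g$-submodule of its lowest eigenspace generates a Weyl module with free quotient. By induction $Z\in\Vk$.

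A short complex in $\Vk$ is exact if it is exact modulo $\n$, because its terms are free. So \eqref{blocks} and \eqref{ncoinv} give (W2) and (W3).

Finally, let $\yc$ span $\Hom(\V_\lambda\boxtimes\V_\lambda,\V'_{2\lambda^*})$. On the lowest eigenspaces, $\yc(a,x)b$ is $x^{h_{2\lambda}-2h_\lambda}$ times the Cartan product of $a$ and $b$, which is symmetric. So the braiding multiplies $\yc$ by $e^{\pi\mathrm i(h_{2\lambda}-2h_\lambda)}=\chi(\lambda,\lambda)$. This is (W4). \epf

\section{A fiber functor}

In this Section and the next, $\ec$ is a category of Weyl type. For $X\in\ec$ and $\lambda\in P^+$, define a $P$-graded space $H^\lambda(X)$ by
$$H^\lambda(X)_\mu=M^*_{\lambda+\mu}(\Delta_\lambda\ot X).$$
By (W3) and the classical bound on tensor product multiplicities, $\dim H^\lambda(X)_\mu$ is at most the coefficient of $e^\mu$ in $\ch X$, with equality for $\lambda\gg0$.

For $f\in H^\lambda(X)_\mu$ and $g\in H^\eta(Y)$, we define $f*g\in H^{\lambda+\eta}(X\ot Y)$ by
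\begin{equation}\label{star}
\begin{aligned}
f*g&=\chi(\eta,\mu)^{-1}(f\cdot g)\circ(1\ot c_{\Delta_\eta,X}\ot1)(\iota_{\lambda,\eta}\ot1\ot1)\\
&=\chi(\eta,\lambda+\mu)^{-1}(f\cdot g)\circ(c_{\Delta_\eta,\Delta_\lambda\ot X}\ot1)(\iota_{\eta,\lambda}\ot1\ot1).
\end{aligned}
\end{equation}
By Lemma \ref{iota}, the two expressions agree and $*$ is associative. We view $t_\eta$ in $H^\eta(\Delta_0)_0$. Then \eqref{commut} gives $t_\eta*t_\nu=t_{\eta+\nu}$ and
$$f*t_\eta=(t_\eta\cdot f)\circ(\iota_{\eta,\lambda}\ot1)=t_\eta*f.$$
So multiplication by the $t_\eta$ makes the $H^\lambda(X)$ a direct system, and $*$ passes to the limit. Put
$$\Phi^*(X)=\varinjlim_\lambda H^\lambda(X),\qquad \Phi(X)_\mu=(\Phi^*(X)_\mu)^*.$$
We denote the class of $f$ by $[f]$. The functor $\Phi$ is exact, $\Phi(\Delta_0)=\C$, and $\ch\Phi(X)\le\ch X$ coefficientwise.

\begin{lema}\label{product}
The product $*:\Phi^*(X)\ot\Phi^*(Y)\to\Phi^*(X\ot Y)$ is bijective.
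\end{lema}

\pf Number the distinct weights $\mu^1,\dots,\mu^s$ in $\ch X$ so that $\mu^a<\mu^b$ implies $a<b$. For $\lambda\gg0$, let $Z^\lambda_a$ be the quotient of $\Delta_\lambda\ot X$ with constituents $\lambda+\mu^1,\dots,\lambda+\mu^a$. The spaces $\bigoplus_\xi M_\xi^*(Z^\lambda_a\ot Y)$ form an increasing filtration of $H^\lambda(X\ot Y)$. Fix $a$ and put $\nu=\lambda+\mu^a$. The $a$-th factor of the filtration is
$$H^\lambda(X)_{\mu^a}\ot H^\nu(Y).$$
The symbol in this factor of an element $e$ of the $a$-th term is the map $b\mapsto e\circ(b\ot1)$, where $b\in M_\nu(Z_a^\lambda)=\Hom(\Delta_\nu,Z_a^\lambda)$.

Every constituent of $\Delta_\eta\ot Z^\lambda_a$ is $\le\eta+\lambda+\mu^{a'}$ for some $a'\le a$. Hence $\iota_{\eta,\lambda}\ot1$ induces a morphism $j:Z_a^{\eta+\lambda}\to\Delta_\eta\ot Z_a^\lambda$. For $b:\Delta_{\eta+\nu}\to Z_a^{\eta+\lambda}$ we have $jb=(1\ot b')\iota_{\eta,\nu}$ for a unique $b'\in M_\nu(Z^\lambda_a)$. The map $b\mapsto b'$ is the transpose of multiplication by $t_\eta$. So $t_\eta*e=(t_\eta\cdot e)\circ(j\ot1)$ lies in the $a$-th term, and
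$$(t_\eta*e)\circ(b\ot1)=t_\eta*\big(e\circ(b'\ot1)\big).$$
The filtrations therefore pass to the limit, where the $a$-th factor becomes $\Phi^*(X)_{\mu^a}\ot\Phi^*(Y)$.

Now let $f\in H^\lambda(X)_{\mu^a}$ and $g\in H^\eta(Y)$. In the same way, the first line of \eqref{star} gives $f*g=(f\cdot g)\circ(j'\ot1)$ for a morphism $j':Z_a^{\lambda+\eta}\to Z^\lambda_a\ot\Delta_\eta$ independent of $g$ and $Y$. Write $j'b=(b''\ot1)\iota_{\nu,\eta}$. Then
$$(f*g)\circ(b\ot1)=f(b'')\,t_\nu*g,\qquad f(b'')=(f*t_\eta)(b).$$
Thus $[f*g]$ lies in the $a$-th term and has symbol $[f]\ot[g]$. This proves the Lemma. \epf

\begin{teo}\label{fiber}
$\Phi$ is an exact monoidal functor from $\ec$ to $P$-graded vector spaces, and $\ch\Phi(X)=\ch X$. For each $X$, the map $H^\lambda(X)\to\Phi^*(X)$ is bijective for $\lambda\gg0$.
\end{teo}

\pf The functor is monoidal by Lemma \ref{product}. The element $t_\nu\in H^0(\Delta_\nu)$ has non-zero class, since $t_\eta\cdot t_\nu\neq0$ for all $\eta$. So $\Phi(\Delta_\nu)\ne0$, and $\dim\Phi(Z)$ is at least the number of factors in a filtration of $Z$.

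Fix $\xi\in P^+$. By Weyl's dimension formula, the simple summands of $V(\xi)^{\ot n}$ have dimension at most $Cn^d$, with $C$ and $d$ independent of $n$. Therefore
$$(\dim\Phi(\Delta_\xi))^n=\dim\Phi(\Delta_\xi^{\ot n})\ge\frac{(\dim V(\xi))^n}{Cn^d},\qquad n\ge1.$$
Hence $\dim\Phi(\Delta_\xi)\ge\dim V(\xi)$. The inequality $\ch\Phi(X)\le\ch X$ is thus an equality for $X=\Delta_\xi$, and by exactness for all $X$. Finally $H^\lambda(X)\to\Phi^*(X)$ is onto for $\lambda\gg0$, and the dimensions agree. \epf

We identify $\Phi(X\ot Y)$ with $\Phi(X)\ot\Phi(Y)$, and we use the same letter for a morphism and for its image under $\Phi$. An element $f\in M_\nu^*(Z)=H^0(Z)_\nu$ defines a linear form $\widehat f$ on $\Phi(Z)$, supported on weight $\nu$. This is natural in $Z$, and $\widehat{f\cdot g}=\widehat f\ot\widehat g$.

Note that $g\in H^\lambda(X)$ gives two linear forms, $[g]$ on $\Phi(X)$ and $\widehat g$ on $\Phi(\Delta_\lambda)\ot\Phi(X)$. Let $v_\lambda\in\Phi(\Delta_\lambda)_\lambda$ be the vector with $\widehat t_\lambda(v_\lambda)=1$. Then $\iota\,v_{\lambda+\mu}=v_\lambda\ot v_\mu$.

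\begin{lema}\label{rules}
(a). The map $f\mapsto\widehat f$ identifies $M^*_\nu(Z)$ with $(\Phi(Z_{\le\nu})_\nu)^*$. If $z$ is a natural endomorphism of $\Phi$ of degree $\gamma\notin Q^+$, then $\widehat f\circ z=0$.

(b). $\widehat g(v_\lambda\ot x)=[g](x)$ for $g\in H^\lambda(X)$ and $x\in\Phi(X)$.

(c). $(\widehat f\ot1)\,c_{Y,Z}(y\ot x)=\chi(\mu,\nu)\widehat f(x)\,y$ for $f\in M_\nu^*(Z)$, $y\in\Phi(Y)_\mu$ and $x\in\Phi(Z)$.
\end{lema}

\pf (a). The first claim reduces by naturality to $Z=\Delta_\nu$. For the second, $\Phi(Z_{\le\nu})$ has no vector of weight $\nu-\gamma$.

(b). The maps $H^\eta(\Delta_\lambda\ot X)\to H^{\eta+\lambda}(X)$, $e\mapsto e\circ(\iota_{\eta,\lambda}\ot1)$, commute with the transition maps. Their limit $\epsilon$ sends $\widehat g$ to $[g]$. Let $e\in H^\eta(\Delta_\lambda)_\mu$ and $e'\in H^{\eta'}(X)$. By \eqref{star} and Lemma \ref{iota},
$$(e*e')\circ(\iota_{\eta+\eta',\lambda}\ot1)=\chi(\eta',\lambda-\mu)\,(e\circ\iota_{\eta,\lambda})*e'.$$
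Here $e\circ\iota_{\eta,\lambda}=[e](v_\lambda)\,t_{\eta+\lambda}$, which vanishes unless $\mu=\lambda$. So $\epsilon$ is evaluation of the first factor at $v_\lambda$.

(c). Let $g\in H^\lambda(Y)_\mu$. By \eqref{star} and \eqref{commut},
$$(f*g)\circ(1\ot c_{Y,Z})=\chi(\lambda,\nu)^{-1}(f\cdot g)\circ c_{\Delta_\lambda\ot Y,Z}=\chi(\mu,\nu)\,g*f.\qedhere$$
\epf

\section{Lifting to the quantum group}

The aim of this Section is the following result.

\begin{teo}\label{lifting}
Let $\ec$ be of Weyl type. Then $\Phi$ lifts to an exact braided monoidal functor $\Phi:\ec\to\Rk$ with $\Phi(\Delta_\lambda)\simeq W(\lambda)$ for all $\lambda$. For every $Z\in\ec$, it induces a bijection $\Hom(Z,\Delta_0)\to\Hom(\Phi(Z),\C)$.
\end{teo}

We call a homogeneous natural endomorphism $z$ of $\Phi$ \emph{skew-primitive} if it acts on tensor products by $z\ot K+K'\ot z$, where $K$ and $K'$ are characters of $P$. The next Lemma plays the part of the degree arguments in the proof of \cite[Theorem 5.2]{AS}.

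\begin{lema}\label{primitive}
Let $z$ be skew-primitive of degree $\gamma\notin Q^+$. If $zv_{\omega_j}=0$ for all $j$, then $z=0$.
\end{lema}

\pf As $\iota$ is injective, $zv_\lambda=0$ for all $\lambda$. For $g\in H^\lambda(X)$ and $x\in\Phi(X)$, Lemma \ref{rules} (a), (b) gives $0=\widehat g(z(v_\lambda\ot x))=K'(\lambda)\,[g](zx)$. \epf

The \emph{$i$-string} of $\Phi(\Delta_\lambda)$ is the sum of its weight spaces of weights $\lambda-n\alpha_i$. These are lines for $0\le n\le\lambda_i$, and zero otherwise.

\begin{lema}\label{strings}
Fix $i$. There are generators $u^\lambda_n$ of the spaces $\Phi(\Delta_\lambda)_{\lambda-n\alpha_i}$ such that $u_0^\lambda=v_\lambda$ and
\begin{equation}\label{iotau}
\iota_{\lambda,\eta}\,u_n^{\lambda+\eta}=\sum_{a+b=n}q_i^{a(\eta_i-b)}\,u^\lambda_a\ot u^\eta_b.
\end{equation}
\end{lema}

\pf Let $x\in\Phi(\Delta_{\lambda+\eta})$ have weight $\lambda+\eta-\beta$. Lemma \ref{rules} (c), applied to $\iota_{\lambda,\eta}x$, gives
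\begin{equation}\label{swap}
(1\ot\widehat t_\eta)\iota_{\lambda,\eta}x=\chi(\beta,\eta)\,(\widehat t_\eta\ot1)\iota_{\eta,\lambda}x.
\end{equation}
Put $v=v_{\omega_i}$ and choose $0\neq u\in\Phi(\Delta_{\omega_i})_{\omega_i-\alpha_i}$. By \eqref{swap}, the image of $\iota_{\omega_i,\omega_i}$ in weight $2\omega_i-\alpha_i$ is spanned by $v\ot u+q_i\,u\ot v$. Also, for $j\ne i$, the vectors $u\ot v_{\omega_j}$ and $v_{\omega_j}\ot u$ come from the same vector of $\Phi(\Delta_{\omega_i+\omega_j})$.

Write $\lambda=\omega_{j_1}+\dots+\omega_{j_s}$ and embed $\Phi(\Delta_\lambda)$ in $\bigotimes_l\Phi(\Delta_{\omega_{j_l}})$ by $\iota$. Let $I=\{l:j_l=i\}$. For $A\subset I$, let $x_A$ be the tensor with $u$ at the places in $A$ and highest vectors elsewhere. Let $e(A)$ be the number of pairs $l<l'$ with $l\in A$ and $l'\in I\smallsetminus A$.

Assume first that $I$ is an interval. By coassociativity, an element of $\Phi(\Delta_\lambda)$ lies in the image of $\iota$ at any two adjacent places. This forces its line of weight $\lambda-n\alpha_i$ to be spanned by
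$$u_n^\lambda:=\sum_{|A|=n}q_i^{e(A)}x_A.$$
By the first paragraph, exchanging two adjacent distinct fundamental weights acts on these vectors as the flip. So the same formula for $u^\lambda_n$ holds for every order of the summands, and \eqref{iotau} follows by concatenation. \epf

\pf[Proof of Theorem \ref{lifting}]
{\it Step I}. We construct the $F_i^{(n)}$. Fix $i$, and define a natural endomorphism $G_n$ of $\Phi$, of degree $-n\alpha_i$, by
$$[g](G_nx)=\widehat g(u_n^\lambda\ot x),\qquad g\in H^\lambda(X),\quad x\in\Phi(X).$$
This is compatible with the transition maps, since $(\widehat t_\eta\ot1)\iota\,u_n^{\eta+\lambda}=u_n^\lambda$. We have $G_0=\id$ by Lemma \ref{rules} (b).

Let $f\in H^\lambda(X)_\mu$ and $g\in H^\eta(Y)$. The second line of \eqref{star}, \eqref{iotau} and Lemma \ref{rules} (c) give
\begin{align*}
[f*g](G_n(x\ot y))&=\sum_{a+b=n}q_i^{a(\lambda_i-b)}\,\frac{\chi(\eta-a\alpha_i,\lambda+\mu)}{\chi(\eta,\lambda+\mu)}\,\widehat f(u_b^\lambda\ot x)\,\widehat g(u_a^\eta\ot y)\\
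&=\sum_{a+b=n}q_i^{-ab-a\mu_i}\,[f](G_bx)\,[g](G_ay).
\end{align*}
That is, $G_n=\sum q_i^{-ab}K_i^{-a}G_b\ot G_a$ on tensor products. It follows that the operators
$$F_i^{(n)}:=(-1)^nq_i^{-n(n-1)}G_nK_i^n$$
satisfy \eqref{coF}.

We prove \eqref{divided} for $a,b\ge1$ by induction on $a+b$. Since \eqref{coF} is compatible with these relations, the difference of the two sides is skew-primitive once the relations of lower degree hold. Its degree is $-(a+b)\alpha_i$, so it kills every $v_{\omega_j}$. It vanishes by Lemma \ref{primitive}. Thus each $\Phi(X)$ is a $B_i$-module.

Let $0\ne g\in M^*_{2\omega_i-\alpha_i}(\Delta_{\omega_i}\ot\Delta_{\omega_i})$. The form $\widehat g$ is non-zero and kills the image of $\iota$. In the notation of the preceding proof it kills $v\ot u+q_i\,u\ot v$, so $\widehat g(u\ot v)\neq0$. Hence $F_i^{(1)}v\neq0$. By \eqref{coF}, $F_i^{(n)}v_\lambda\ne0$ for $n\le\lambda_i$. So the $i$-string of $\Phi(\Delta_\lambda)$ is isomorphic, as a $B_i$-module, to the Weyl module of $U_i$ with highest weight $\lambda$.

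\medbreak
{\it Step II}. We construct the $E_i^{(n)}$. Let $X\in\ec$, $\lambda\gg0$ and $Z=\Delta_\lambda\ot X$. For a coset $S$ of $\Z\alpha_i$ in $P$, let $Z_{\le S}$ be the truncation of $Z$ to the weights lying below some element of $S$. Consider the quotient $B_i$-module
$$\Phi(Z)\to N:=\bigoplus_S\ \bigoplus_{\mu\in S}\Phi(Z_{\le S})_\mu.$$
It is filtered by the $i$-strings of the $\Phi(\Delta_\nu)$, one for each factor $\Delta_\nu$ of $Z$. By Step I and Theorem \ref{known} (c), $N$ extends to a $U_i$-module. If $\ch X=\sum m_\mu e^\mu$, then
$$\dim N=\sum_\mu m_\mu(\lambda_i+\mu_i+1)=(\lambda_i+1)\dim\Phi(X).$$

The filtration has $\dim\Phi(X)$ factors, all of them cyclic. Hence the space $\overline N=N/\sum_{n>0}F_i^{(n)}N$ has dimension at most $\dim\Phi(X)$. By Lemma \ref{rules} (a), the forms $\widehat g$ with $g\in H^\lambda(X)$ factor through $\overline N$. By Lemma \ref{rules} (b) and Theorem \ref{fiber}, they separate the points of $v_\lambda\ot\Phi(X)$. So $v_\lambda\ot\Phi(X)$ maps onto $\overline N$, and therefore generates $N$.

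Let $W$ be the $i$-string of $\Phi(\Delta_\lambda)$. The $B_i$-linear map $W\ot\Phi(X)\to N$ is then onto, and it is bijective by dimension. By Lemma \ref{rankone} (a), $\Phi(X)$ extends to a $U_i$-module. By Theorem \ref{known} (c) the extension is unique, natural in $X$ and compatible with tensor products. We obtain natural endomorphisms $E_i^{(n)}$ of $\Phi$ which satisfy \eqref{coE} and all the relations of rank one.

\medbreak
{\it Step III}. We prove \eqref{mixed} for $a,b\ge1$ by induction on $a+b$. Let $z$ be the difference of the two sides. By \eqref{coF}, \eqref{coE}, the symmetry of $\chi$ and the inductive hypothesis, $z$ acts on tensor products by $z\ot K_j^b+K_i^{-a}\ot z$. Its degree $a\alpha_i-b\alpha_j$ is not in $-Q^+$, so $z$ kills all $v_\lambda$. The degree is not in $Q^+$ either, so $z=0$ by Lemma \ref{primitive}.

\medbreak
{\it Step IV}. We show that the remaining relations of $U^\pm$ hold. Let $I$ be the kernel of the map from the free algebra on the $F_i^{(n)}$, $n>0$, onto $U^-$. Suppose that $z\in I$, of degree $-\beta$, acts non-trivially on some $\Phi(X)$, with $\beta$ of minimal height. By \eqref{mixed} and \eqref{linking}, on vectors of weight $\mu$ we have
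$$E_i^{(n)}z=zE_i^{(n)}+\sum_{1\le s\le n}z_sE_i^{(n-s)}.$$
Here $z_s$ is an element of the free algebra, of degree $-\beta+s\alpha_i$, which depends only on $z,i,n,s,\mu$. The same identity holds in $\dot U$, where $z$ is zero. By the triangular decomposition of $\dot U$, each $z_s$ lies in $I$. By minimality it acts as zero.

Thus $z$ commutes with all the $E_i^{(n)}$. There is an $i$ with $\langle\beta,\alpha_i^\vee\rangle>0$, so $z$ acts as zero by Lemma \ref{rankone} (b). This is a contradiction. The argument for $U^+$ is symmetric. Hence $\Phi$ is an exact monoidal functor to $\Rk$.

\medbreak
{\it Step V}. We identify the $\Phi(\Delta_\nu)$. Let $\sigma=(N-1)\rho$ with $N$ as in Theorem \ref{known} (b). Then $\Phi(\Delta_\sigma)\simeq W(\sigma)$, since it has the character of this simple module. The object $Z=\Delta_\sigma\ot\Delta_\sigma\ot\Delta_\nu$ has $\nu$ as a constituent. Its image $\Phi(Z)$ is projective, so it has a Weyl filtration.

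For a lower set $\Lambda$, the truncation $\Phi(Z)_\Lambda$ is the largest quotient of $\Phi(Z)$ whose composition factors are indexed by $\Lambda$. The module $\Phi(Z_\Lambda)$ is such a quotient and has the same dimension, so the two coincide. Comparing the truncations $\le\nu$ and $<\nu$, we get $\Phi(\Delta_\nu)^{\oplus m}\simeq W(\nu)^{\oplus m}$ with $m>0$. Hence $\Phi(\Delta_\nu)\simeq W(\nu)$.

Consequently $\Phi$ commutes with all truncations. Since $0$ is minimal in $P^+$, any morphism $Z\to\Delta_0$ factors through $Z_{\le0}$, which is a sum of copies of $\Delta_0$. The same holds for $\Phi(Z)$. This gives the last claim of the Theorem.

\medbreak
{\it Step VI}. We show that $\Phi$ is braided. Let $d_{Y,Z}$ be the difference between $\Phi(c_{Y,Z})$ and the braiding of $\Rk$. By \eqref{Rmatrix} and Lemma \ref{rules} (a), (c),
\begin{equation}\label{difference}
(\widehat f\ot1)\,d_{Y,Z}=0,\qquad f\in M_\nu^*(Z).
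\end{equation}
For $Z=\Delta_\sigma$, duality turns $d_{Y,Z}$ into a morphism to $W(\sigma)$ whose image misses the highest weight. As $W(\sigma)$ is simple, $d_{Y,\Delta_\sigma}=0$. By the hexagon axiom, $d_{Y,\Delta_\sigma\ot X}$ is then $1\ot d_{Y,X}$ preceded by an isomorphism. So \eqref{difference} and Lemma \ref{rules} (b) give $([g]\ot1)\,d_{Y,X}=0$ for all $g\in H^\sigma(X)$. We can take $\sigma\gg0$, hence $d_{Y,X}=0$. \epf

\section{The Kazhdan--Lusztig correspondence}

\subsection*{Negative levels}
We first obtain an intrinsic description of $\Rk$.

\begin{teo}\label{characterization}
Let $\ac$ be a highest weight category with a braided monoidal structure which is bilinear and right exact in each variable. Let $\ec\subset\ac$ consist of the objects filtered by the standard objects $\Delta_\lambda$. The following conditions are equivalent.

(a). $\ec$ is of Weyl type, and $\ac$ has an involutive anti-equivalence $Y\mapsto Y'$ which exchanges standard and costandard objects, with natural isomorphisms $\Hom(X,Y')\simeq\Hom(X\ot Y,\Delta_0)$.

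(b). There is a braided monoidal equivalence $\ac\to\Rk$ sending each $\Delta_\lambda$ to $W(\lambda)$.
\end{teo}

\pf (b) $\implies$ (a) follows from Theorem \ref{known} (a) and \eqref{Rmatrix}.

(a) $\implies$ (b). Let $\Phi$ be as in Theorem \ref{lifting}. Every object of $\Rk$ is a quotient of a projective module of the form $\Phi(X)$, because $\Phi(\Delta_\sigma\ot\Delta_\sigma\ot\Delta_\nu)$ maps onto $W(\nu)$.

Let $T$ be tilting. Then so is $T'$, and both lie in $\ec$. The canonical pairing $T\ot T'\to\Delta_0$ gives a morphism $\theta:\Phi(T)\to\Phi(T')^*$. For $X\in\ec$, consider
\begin{equation}\label{composite}
\Hom(X,T)\xrightarrow{\ \Phi\ }\Hom(\Phi(X),\Phi(T))\xrightarrow{\ \theta\ }\Hom(\Phi(X),\Phi(T')^*).
\end{equation}
The composite is the map $\Hom(X\ot T',\Delta_0)\to\Hom(\Phi(X\ot T'),\C)$, so it is bijective. Choosing $X$ such that $\Phi(X)$ maps onto $\Phi(T')^*$, we see that $\theta$ is onto. The same holds with $T$ and $T'$ exchanged, so $\theta$ is bijective by dimension. Hence $\Phi(T)$ is tilting, and the first map in \eqref{composite} is bijective.

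Each $Y\in\ec$ fits in an exact sequence $0\to Y\to T\to Y_1\to0$ with $T$ tilting and $Y_1\in\ec$. Using this twice, we see that $\Phi$ is fully faithful. For $X\in\ec$, the group $\Ext^1(X,Y)$ is the cokernel of $\Hom(X,T)\to\Hom(X,Y_1)$, and likewise in $\Rk$. So $\Phi$ is bijective on $\Ext^1$. It is therefore an equivalence of exact categories from $\ec$ to the modules with a Weyl filtration.

Assume that $\Phi(X)$ is projective. Then $\Ext^1(X,\ec)=0$. In every finite truncation of $\ac$ containing $X$, the kernel of a projective cover of $X$ lies in $\ec$. So $X$ is projective in $\ac$. A projective cover of $W(\lambda)$ has a kernel with a Weyl filtration, hence it comes from an epimorphism $X\to\Delta_\lambda$. Thus $\ac$ has enough projectives, they lie in $\ec$, and $\Phi$ identifies them with the projectives of $\Rk$.

By means of projective presentations, $\Phi$ extends to an equivalence $\ac\to\Rk$. The monoidal structure and its compatibility with the braidings extend as well, since both tensor products are right exact. \epf

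\begin{teo}\label{negative}
Let $\kappa<0$ be rational. There is a braided monoidal equivalence $\Kk\to\Rk$ sending $\V_\lambda$ to $W(\lambda)$. In particular $\Kk$ is rigid.
\end{teo}

\pf At negative level $\Kk$ consists of the modules of finite length in $\Ok$. It is a highest weight category with standard objects $\V_\lambda$ and costandard objects $\V'_{\lambda^*}$, see \cite[Part I]{KL} and \cite{So}; we may use the order $\le$ by Lemma \ref{linkage}. The module $\V_0$ is simple by the same Lemma, so $\V_0\simeq\V_0'$. The symmetries of intertwining operators give $\Hom(X,Y')\simeq\Hom(X\boxtimes Y,\V_0')$. Now apply Proposition \ref{affine} (a) and Theorem \ref{characterization}. \epf

\subsection*{Admissible levels}
Let $\kappa>0$. We apply Theorem \ref{lifting} to the category in Proposition \ref{affine} (b), and compose with the duality of $\Rk$, which also reverses arrows and tensor factors. This gives an exact braided monoidal functor
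\begin{equation}\label{positive}
\begin{gathered}
\Psi:\Vk\to\Rk,\qquad\Psi(\V_\lambda)\simeq W(\lambda^*)^*,\\
\Hom(\V_0,Z)\xrightarrow{\ \sim\ }\Hom(\C,\Psi(Z)).
\end{gathered}
\end{equation}

Write $\kappa=p/p'$ in lowest terms. Let $\vartheta$ be the highest root if $p'$ is prime to $r$, and the highest short root otherwise. The level is \emph{admissible} if $p>\langle\rho,\vartheta^\vee\rangle$, which we assume from now on. Put
$$C=\{\lambda\in P^+:\langle\lambda+\rho,\vartheta^\vee\rangle<p\}.$$
We need two known facts.
\begin{itemize}
\item The modules in $\Kk$ which are modules over the simple vertex algebra $L_k(\g)=\LL_0$ form a semisimple category $\Ck$, with simple objects $\LL_\lambda$, $\lambda\in C$ \cite{Ar}. This is the category of ordinary modules. It is braided monoidal, with product $\boxtimes$, unit $\LL_0$ and twist $e^{2\pi\mathrm iL_0}$ \cite{CHY}.
\item The $W(\lambda)$, $\lambda\in C$, are simple tilting modules. They are exactly the simple objects of the semisimple ribbon category $\Tk$ of tilting modules in $\Rk$ modulo negligible morphisms \cite{AP, Sa}.
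\end{itemize}

\begin{lema}\label{rigid}
If $\lambda\in C$, then $\V_\lambda$ is rigid in $\Vk$, with dual $\V_{\lambda^*}$.
\end{lema}

\pf The fundamental alcove of $\wc_\kappa$ is cut out of the dominant chamber by $\langle\xi,\vartheta^\vee\rangle<p$, and $\rho$ lies in its interior. Let $\nu\neq0$ be dominant with $\nu+\rho\in\wc_\kappa\rho$. A minimal gallery from $\rho$ to $\nu+\rho$ stays in the dominant chamber and first crosses the wall $\langle\xi,\vartheta^\vee\rangle=p$. Each of its reflections adds a positive multiple of a positive root. As $\vartheta^\vee$ is dominant, we get
$$\langle\nu+\rho,\vartheta^\vee\rangle\ge2p-\langle\rho,\vartheta^\vee\rangle>\langle\lambda+\lambda^*+\rho,\vartheta^\vee\rangle.$$
So $\nu\not\le\lambda+\lambda^*$.

The module $\V_{\lambda^*}\boxtimes\V_\lambda$ contains $\V_0$, with quotient filtered by modules $\V_\nu$ with $0\ne\nu\le\lambda+\lambda^*$. By Lemma \ref{linkage} (b) and the above, $\V_0$ is a direct summand. We thus have a split epimorphism $\V_{\lambda^*}\boxtimes\V_\lambda\to\V_0$, and likewise a split monomorphism $\V_0\to\V_\lambda\boxtimes\V_{\lambda^*}$.

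Their images under $\Psi$ are non-zero. So they are non-zero multiples of the evaluation and the coevaluation of the simple module $\Psi(\V_\lambda)\simeq W(\lambda)$. After rescaling, the two duality identities hold in $\Rk$. They hold in $\Vk$ because Weyl modules have only scalar endomorphisms. \epf

\begin{teo}\label{admissible}
At every admissible level there is a braided monoidal equivalence $\Ck\to\Tk$ which preserves the twists and sends $\LL_\lambda$ to $W(\lambda)$ for all $\lambda\in C$.
\end{teo}

\pf Let $\pc\subset\Vk$ be the full subcategory of finite direct sums of tensor products of the $\V_\lambda$, $\lambda\in C$. It is rigid by Lemma \ref{rigid}. As $\Hom(X,Y)\simeq\Hom(\V_0,Y\boxtimes X^*)$ in $\pc$, \eqref{positive} shows that $\Psi$ is fully faithful on $\pc$. Its values there are tilting modules. So it induces a full and essentially surjective braided functor $\pc\to\Tk$.

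Let $J$ be the maximal ideal of $\V_0$, and let $\Pi(X)=X/JX\in\Ck$. Let $\yc$ be an intertwining operator on $X\ot Y$ and $a\in J$. The matrix coefficients obtained by letting the field of $a$ act on $X$, on $Y$, or on the image of $\yc$ are expansions of one rational function. So $J$ kills the image of $\yc$ if and only if $\yc$ factors through $\Pi(X)\ot\Pi(Y)$. Hence the projections induce isomorphisms $\Pi(X\boxtimes Y)\simeq\Pi(X)\boxtimes\Pi(Y)$. By naturality of the constraints, $\Pi$ is braided monoidal; compare \cite{MY}.

The functor $\Pi:\pc\to\Ck$ is essentially surjective, since $\Pi(\V_\lambda)=\LL_\lambda$ for $\lambda\in C$. Also $h_\nu\ge0$ for all $\nu\in P^+$, so $\V_0$ is projective in $\Ok$ by the proof of Lemma \ref{linkage} (b). Therefore $\Pi$ is surjective on $\Hom(\V_0,Z)$. By rigidity it is full on $\pc$.

Now let $G$ be any full linear monoidal functor from $\pc$ to a semisimple category with simple unit, and let $f:\V_0\to Z$ be a morphism in $\pc$. Then $G(f)\neq0$ if and only if $G(f)$ has a left inverse. By fullness, this happens if and only if $gf\neq0$ for some $g:Z\to\V_0$. The last condition does not involve $G$. By rigidity, all such functors have the same kernel $\mathcal N$. Hence
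$$\Ck\simeq\pc/\mathcal N\simeq\Tk$$
as braided categories, with $\LL_\lambda$ corresponding to $W(\lambda)$. The twists agree because $e^{2\pi\mathrm ih_\lambda}=\chi(\lambda,\lambda+2\rho)$. \epf

\begin{obs}
(i). For $p'=1$, Theorem \ref{admissible} gives the equivalence of \cite{F} at all positive integer levels. The proof uses neither negative levels nor the Verlinde formula.

(ii). The functor \eqref{positive} exists for every positive rational $\kappa$, admissible or not. We have shown that it is fully faithful only on $\pc$, at admissible levels. We do not know whether it is always fully faithful on all of $\Vk$.
\end{obs}

\end{document}
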